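# Quasimodes are almost surely modes: complex germs, KAM tori and Percival's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for almost every Hamiltonian on a closed manifold, the quasimodes of Maslov's complex germ theory are true eigenfunctions up to $O(h^\infty)$. For almost every Riemannian metric, the same holds for the real and imaginary parts of Gaussian beams and of KAM quasimodes. We deduce the splitting of the spectrum conjectured by Percival: a set of eigenfunctions, of density equal to the Liouville measure of the KAM set, concentrates on individual tori. The results hold in all dimensions and do not assume near-integrability. The Riemannian statements on KAM tori exclude the manifolds, other than the torus, that are finitely covered by a torus.

## 1. Introduction

### 1.1. The problem and previous results

The canonical operator and the complex germ [DMN, M] attach to a stable invariant torus a family of *quasimodes*, which solve the eigenvalue equation up to $O(h^\infty)$. The extreme cases are Gaussian beams on elliptic closed geodesics [R] and quasimodes on KAM tori [C1, L, Po].

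A quasimode locates an eigenvalue, but Arnol'd [A] showed by a symmetric example that it need not be near any eigenfunction. Other eigenvalues, coming from other parts of phase space, may be $O(h^\infty)$-close. This leaves two basic questions.

1. For a typical operator, are the quasimodes eigenfunctions?
2. Does the spectrum split, as Percival [Pe] conjectured, into a regular part carried by the invariant tori and an irregular part, in proportion to their phase space volumes?

The best results I know all use Hassell's idea [H] of varying a parameter.

- Colin de Verdière [C2] treats conformal perturbations of a surface that are flat along an elliptic closed geodesic. For almost every parameter he finds eigenfunctions localized on the geodesic. He notes that he cannot prove that they are close to combinations of the quasimodes.
- Gomes proves Percival's splitting for almost every mushroom billiard [G1]. He also proves failure of quantum ergodicity for almost every parameter in near-integrable Gevrey families [G2].
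- In such families on surfaces, Gomes and Hassell [GH] show that almost every KAM torus receives *positive* mass from some semiclassical measure. Yuan and Li [YL] give a higher-dimensional version.
- Li and Zworski [LZ] obtain bouncing-ball eigenfunctions for almost every stretched stadium.

None of these results identifies an individual eigenfunction with a quasimode. We do so for all sufficiently high quasimodes, outside a single null set of operators.

### 1.2. Setting

Let $M$ be a closed connected manifold of dimension $d\ge2$, and let $\pi:T^*M\to M$ be the projection. Operators act on half-densities. We treat two classes $\mathcal F$ of symbols.

**(H)** $\mathcal F$ consists of all real smooth functions on $T^*M\setminus0$ that are homogeneous of degree 2.

**(R)** $\mathcal F$ consists of the smooth fibrewise quadratic forms.

Fix a positive $p_0\in\mathcal F$. Fix $f_1,f_2,\ldots\in\mathcal F$ with $C^\infty$-dense span, such that $\sum\sup|f_i/p_0|<1$ and $\sum\|f_i\|_{C^s}<\infty$ for all $s$, the norms being taken on $\{p_0=1\}$. Put
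$$p_t=p_0+\sum t_if_i,\qquad t\in[-1,1]^{\mathbb N}.$$
"Almost every" refers to the product of the uniform probability measures.

In case (R), $P_t$ is the nonnegative Laplacian of the metric dual to $p_t$, and $Q_i=\partial_{t_i}P_t$. In case (H), $P_t=P_0+\sum t_iQ_i$, where $P_0,Q_i$ are self-adjoint classical pseudodifferential operators with principal symbols $p_0,f_i$, and the series converges absolutely in $\Psi^2_{\rm cl}$. In both cases $Q_i$ has principal symbol $f_i$.

We usually omit $t$. Let $\Sigma=\{p=1\}$, let $X$ be the Hamiltonian field of $p$, and let $\mu_L$ be the Liouville probability measure on $\Sigma$. Let $E_1\le E_2\le\cdots$ be the eigenvalues of $P$, with orthonormal eigenfunctions $u_j$, taken real in case (R).

Fix a quantization $\operatorname{Op}:C^\infty(\Sigma)\to\Psi^0$ that is self-adjoint on real symbols and has $\operatorname{Op}(1)=1$. Write $W_w(a)=\langle \operatorname{Op}(a)w,w\rangle$.

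**Stable tori.** Let $1\le k\le d$. On $T^*\mathbb T^k\times\mathbb C^{d-k}$ use coordinates $(\theta,I,z)$ and the actions
$$J=(I,|z_1|^2/2,\dots,|z_{d-k}|^2/2).$$
A *chart* is a symplectic embedding $\kappa$ of a neighbourhood of $\mathbb T^k\times0$ into $T^*M$ such that
$$p\circ\kappa=1+(\omega,\Omega)\cdot J+O(|I|^2+|I||z|+|z|^3),\tag{1}$$
where, for some constants $C_l$,
$$|m\cdot\omega+l\cdot\Omega|\ge C_l^{-1}(1+|m|)^{-C_l},\qquad 0\ne(m,l)\in\mathbb Z^k\times\mathbb Z^{d-k}.\tag{2}$$
We call $\Lambda=\kappa(\mathbb T^k\times0)$ a *stable torus*.

For $k=1$ these are the nonresonant elliptic closed orbits. For $k=d$ they are all the smooth embedded invariant Lagrangian tori on which the flow is smoothly conjugate to a Diophantine linear flow. We call the latter *KAM tori*. A *compact family* is a $C^\infty$-compact set of charts with a common domain and common constants $C_l$.

In case (R), the reversed torus $-\Lambda$ is disjoint from $\Lambda$. Otherwise the two would coincide, by minimality. The map $\xi\mapsto-\xi$ reverses the flow, so it would act on $\Lambda$ as $\theta\mapsto\theta_0-\theta$ and would have a fixed point, which is impossible.

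Put $\Lambda^*=\Lambda$ in case (H) and $\Lambda^*=\Lambda\cup(-\Lambda)$ in case (R). Let $\mu_\Lambda$ be the invariant probability measure on $\Lambda^*$, with equal weights on the two tori in case (R).

**Visible tori.** A point $\rho$ of a KAM torus is a *fold* if $\pi|_\Lambda$ has the local form $(x',u)\mapsto(x',u^2)$ there. The image of $\{u=0\}$ is the local caustic. The fold is *simple* if no other point of $\Lambda$ over $\pi\rho$ has velocity tangent to this caustic.

In case (H) every stable torus is called *visible*. In case (R) a stable torus is *visible* if one of the following holds.

- **(V1)** $\pi|_\Lambda$ is an immersion at some point that is alone in its fibre.
- **(V2)** $\Lambda$ is a KAM torus with a simple fold.

Every closed geodesic satisfies (V1).

### 1.3. Results

The first theorem makes no assumption on the dynamics.

**Theorem A.** *For almost every $t$ and every $i$ there is $C$ with the following property. If $0<h<1/2$ and $\Pi$ is the spectral projector of $h^2P$ on an interval of length $\ell$ in $[0,2]$, then*
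$$\inf_{c\in\mathbb R}\|\Pi(h^2Q_i-c)\Pi\|\le Ch^{-d}|\log h|^2\ell^{1/2}+O(h^\infty).\tag{3}$$
*Consequently, suppose $\varepsilon>0$, $\|v_h\|=1$ and $\|(h^2P-1)v_h\|\le h^{2d+\varepsilon}$. Let $u_h$ be any normalized eigenfunction whose eigenvalue satisfies $|h^2E-1|\le h^{2d+\varepsilon}$; one exists. Then $W_{v_h}(f)-W_{u_h}(f)\to0$ for all $f\in\mathcal F$.*

Thus in case (H) every semiclassical measure of such quasimodes is a semiclassical measure of eigenfunctions. In case (R) the same holds for the limiting densities on $M$.

Each stable torus carries quasimodes $v_\nu$, with quasi-eigenvalues $K_\nu$ for $h^2P$. They are indexed by actions $J_\nu$ on a lattice of mesh $h$, and are recalled in §3.

**Theorem B (quasimodes are modes).** *For almost every $t$ the following holds for every compact family of visible stable tori and every $\varepsilon\in(0,1)$. Let $h$ be sufficiently small and $|J_\nu|\le h^\varepsilon$. Then $h^2P$ has exactly one eigenvalue within $h^{2d+3}$ of $K_\nu$ in case (H), and exactly two in case (R), counted with multiplicity. These eigenvalues equal $K_\nu+O(h^\infty)$. For some real $\varphi$, the corresponding eigenfunctions are*
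$$e^{i\varphi}v_\nu\quad\text{in case (H)},\qquad \sqrt2\operatorname{Re}(e^{i\varphi}v_\nu),\ \ \pm\sqrt2\operatorname{Im}(e^{i\varphi}v_\nu)\quad\text{in case (R)},\tag{4}$$
*up to $O(h^\infty)$ in $C^\infty(M)$, uniformly in the family.*

**Theorem C.** *In case (R), for almost every $t$, every KAM torus on which $\pi$ has a critical point has a simple fold. Hence, if $M=\mathbb T^d$ or $M$ is not finitely covered by $\mathbb T^d$, all KAM tori are visible.*

Let $\mathcal K\subset\Sigma$ be the union of all KAM tori.

**Theorem D (Percival's splitting).** *Assume (H), or assume (R) with $M=\mathbb T^d$ or $M$ not finitely covered by $\mathbb T^d$. For almost every $t$ there is a set $\mathcal R\subset\mathbb N$ of density $\mu_L(\mathcal K)$ such that:*

*(a) For $j\in\mathcal R$, the function $u_j$ has the form (4) for a single KAM torus $\Lambda_j$, with error $O(j^{-\infty})$. Moreover $W_{u_j}-\mu_{\Lambda_j}\to0$ in $\mathcal D'(\Sigma)$.*

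*(b) As $n\to\infty$,*
$$\frac1n\sum_{j\le n,\ j\in\mathcal R}W_{u_j}\to\mu_L|_{\mathcal K},\qquad \frac1n\sum_{j\le n,\ j\notin\mathcal R}W_{u_j}\to\mu_L|_{\Sigma\setminus\mathcal K}.$$

*(c) If $\Sigma\setminus\mathcal K$ has positive measure and the flow on it is ergodic, then the $u_j$ with $j\notin\mathcal R$ equidistribute in it, apart from a set of density zero.*

In particular, for almost every metric on any $M$, each nonresonant elliptic closed geodesic carries the entire mass of a sequence of eigenfunctions. Under the hypotheses of Theorem D the same is true of every KAM torus together with its reverse, and quantum ergodicity fails whenever $\mu_L(\mathcal K)>0$.

There are two limitations. In case (R), Theorem B omits KAM tori that are unramified multiple covers of $M$, as on the Klein bottle, and it needs (V1) when $1<k<d$. Also, Theorem D does not say how the irregular eigenfunctions divide among several ergodic components.

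Theorem A follows from the concavity of sums of eigenvalues. It shows that an unwanted eigenfunction with eigenvalue near $K_\nu$ must imitate $v_\nu$ on all observables in $\mathcal F$. A rigidity theorem for invariant distributions (§4) then forces this eigenfunction so close to the torus that the normal form excludes it.

## 2. Proof of Theorem A

Adding a constant, assume $P_t\ge1$. Fix $i$, let a prime denote $\partial/\partial t_i$, and put $Q_{jl}=\langle P'u_j,u_l\rangle$. Uniform ellipticity gives, uniformly in $t$,
$$|\langle P'u,u\rangle|+|\langle P''u,u\rangle|\le C\langle Pu,u\rangle,\qquad E_n\asymp n^{2/d}.$$

Freeze the other parameters. By Rellich's theorem [Ka, VII.3.9], the eigenvalues and eigenfunctions can be arranged in branches analytic in $t_i\in[-1,1]$. Each branch satisfies $|E'|\le CE$, so only finitely many branches meet a given bounded set.

Outside a countable set of $t_i$, two branches that meet coincide identically. At such $t_i$ the compression of $P'$ to each eigenspace is scalar, and
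$$E_j'=Q_{jj},\qquad E_j''=\langle P''u_j,u_j\rangle+2\sum_{l}\frac{|Q_{jl}|^2}{E_j-E_l}.$$
Here and below, terms with $E_j=E_l$ are omitted.

**Off-diagonal entries.** Let $S_n=E_1+\dots+E_n$. Away from crossings,
$$S_n''=\sum_{j\le n}\langle P''u_j,u_j\rangle-2B_n,\qquad B_n=\sum_{j\le n<l}\frac{|Q_{jl}|^2}{E_l-E_j}\ge0.$$
Near a crossing, $S_n$ is a minimum of finitely many analytic functions, so $S_n'$ can only jump down. Both $S_n'$ and the first sum are $O(n^{1+2/d})$. Integrating, we obtain
$$\int_{-1}^1B_n\,dt_i+\operatorname{Var}S_n'\le Cn^{1+2/d}.\tag{5}$$

**Diagonal entries.** Let $\gamma_j=E_{j+1}-E_j=S_{j+1}-2S_j+S_{j-1}$, and put $\delta_n=e^{-\log^2n}$. For $j<n$, integration by parts and (5) give
$$\int_{-1}^1\frac{(\gamma_j')^2}{\gamma_j+\delta_n}\,dt_i\le\big(2\sup|\gamma_j'|+\operatorname{Var}\gamma_j'\big)\sup|\log(\gamma_j+\delta_n)|\le Cn^{1+2/d}\log^2n.$$

**Conclusion.** Define
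$$Z_n=\sum_{j<l\le n}\frac{|Q_{jl}|^2}{E_l-E_j}+\sum_{j<n}\frac{(\gamma_j')^2}{\gamma_j+\delta_n}.$$
The first sum is at most $B_1+\dots+B_n$. By Fubini's theorem, $\mathbb EZ_n\le Cn^{2+2/d}\log^2n$. Hence $Z_n/(n^{2+2/d}\log^4n)$ is almost surely summable over $n=2,4,8,\dots$. In particular, for almost every $t$,
$$Z_n\le C(t)\,n^{2+2/d}\log^4n\qquad\text{for dyadic }n.$$

Choose a dyadic $n\asymp h^{-d}$ exceeding all the indices that occur in $\Pi$. The off-diagonal part of $\Pi P'\Pi$ has squared Hilbert–Schmidt norm at most $2h^{-2}\ell Z_n$. By Cauchy–Schwarz, any two diagonal entries satisfy
$$|Q_{ll}-Q_{jj}|^2\le Z_n(h^{-2}\ell+n\delta_n).$$
This proves (3).

For the last assertion, use the interval of radius $h^{2d+\varepsilon/2}$ about $1$. Then $\|v_h-\Pi v_h\|\le h^{\varepsilon/2}$, and the right side of (3) tends to zero. For unit $w\in\operatorname{Ran}\Pi$ we have $W_w(f_i)=\langle h^2Q_iw,w\rangle+o(1)$. This proves the assertion for each $f_i$, and density gives it on $\mathcal F$. ∎

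## 3. The quasimodes

This section recalls the standard quantum Birkhoff normal form; compare [C1, Po, DR]. We use the semiclassical calculus of [Z].

Fix a chart. Let $2\pi A\in\mathbb R^k$ be the actions of its basic cycles, and let $\vartheta\in\mathbb Z^k$ be their Maslov indices. Put
$$\mathcal H=e^{i(\vartheta/4-A/h)\cdot\theta}L^2(\mathbb T^k\times\mathbb R^{d-k}).$$
The quantized actions $\hat J$ are $hD_\theta$ and $d-k$ harmonic oscillators. They have a joint orthonormal Fourier–Hermite eigenbasis $e_\nu$, indexed by $\nu=(\nu',\nu'')\in\mathbb Z^k\times\mathbb Z_{\ge0}^{d-k}$, with eigenvalues
$$J_\nu=\big(h(\nu'+\vartheta/4)-A,\ h(\nu''+\tfrac12)\big).$$

Call a chart *normalized* if the Taylor series of $p\circ\kappa$ along the torus depends only on $J$. Write $\bar f(J)$ for the average of $f\circ\kappa$ over $\theta$ and the arguments of $z$.

**Proposition 1.** *The charts of a compact family can be replaced by a precompact family of normalized charts for the same tori. There are associated Fourier integral operators $U:\mathcal H\to L^2(M)$ such that $v_\nu=Ue_\nu$ has the following properties, uniformly in the family, for each $\varepsilon\in(0,1)$.*

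*(i) The $v_\nu$ with $|J_\nu|\le h^\varepsilon$ are microlocalized on $\Lambda$ and orthonormal modulo $O(h^\infty)$. They satisfy $(h^2P-K_\nu)v_\nu=O(h^\infty)$, where $K_\nu=1+O(h^\varepsilon)$ is real.*

*(ii) Let $Q\in\Psi^2_{\rm cl}$ be self-adjoint with principal symbol $f$. For these $\nu$,*
$$\langle h^2Qv_\nu,v_\nu\rangle=F(J_\nu;h)+O(h^\infty),$$
*where $F$ is smooth, $F(0;0)=\bar f(0)$ and $\partial_JF(0;0)=\partial_J\bar f(0)$.*

*(iii) $UU^*$ and $U|\hat J|^2U^*$ are semiclassical pseudodifferential operators with principal symbols $\chi$ and $\chi|J|^2$, where $\chi$ is a cutoff equal to 1 near $\Lambda$.*

*Proof.* The canonical operator on the universal cover of the graph of $\kappa$ has scalar monodromy, which the definition of $\mathcal H$ absorbs. It gives a Fourier integral operator $U_0:\mathcal H\to L^2(M)$ that is microlocally unitary near the torus.

Expand the Weyl symbol of $U_0^*h^2PU_0$ in $(I,z,h)$. Give $z$ weight 1, and give $I$ and $h$ weight 2. The bracket $\frac ih[\cdot,\cdot]$ sends weights $a,b$ to weight $a+b-2$. The bracket with $(\omega,\Omega)\cdot J$ multiplies $e^{im\cdot\theta}I^\gamma z^\alpha\bar z^\beta h^s$ by
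$$i\big(m\cdot\omega\pm(\alpha-\beta)\cdot\Omega\big).$$
By (2), in each weight it is invertible on smooth coefficients, modulo polynomials in $(J,h)$.

Conjugation by a factor $e^{ig(\theta)}$ replaces the weight 2 term $hp_1(\theta)$ by its mean. Induction on the weight then gives a real formal series $G$ of weight at least 3 such that conjugation by $e^{i\hat G/h}$ leaves a series in $(J,h)$. Equivalently, it leaves a series in $(\hat J,h)$.

Take compactly supported Borel sums, uniformly over the family. The flow of the principal symbol of $G$ fixes the torus pointwise and supplies the normalized chart. Near the torus, the resulting $U$ conjugates $h^2P$ to an operator $K(\hat J;h)$ plus an operator with zero Taylor series.

By Taylor's formula, a symbol of weight at least $N$ sends $e_\nu$ to a vector of norm $O((|J_\nu|+h)^{N/2})$. This gives (i), with $K_\nu=K(J_\nu;h)$. In the series of $U^*h^2QU$, only the terms with $m=0$ and $\alpha=\beta$ have diagonal matrix elements, which gives (ii). Part (iii) is Egorov's theorem. ∎

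## 4. Rigidity of visible tori

We first record the local form of a caustic.

**Lemma 2.** *In case (R), let $\Lambda\subset\Sigma$ be Lagrangian, and let $\pi|_\Lambda$ have corank $r\ge1$ at $\rho_0$. Choose coordinates $x=(x',x'')$, $x''\in\mathbb R^r$, with $d\pi(T_{\rho_0}\Lambda)=\{dx''=0\}$. Near $\rho_0$, there is a generating function $S(x',\xi'')$ with*
$$\Lambda=\{\xi'=S_{x'},\ x''=-S_{\xi''}\}.$$
*The corank at nearby points is $\dim\ker H$, where $H=S_{\xi''\xi''}$. At $\rho_0$ we have $H=0$, and $XH$ is negative definite.*

*Proof.* The vertical part of the Lagrangian plane $T_{\rho_0}\Lambda$ is the annihilator of its projection. Hence $(x',\xi'')$ are coordinates on $\Lambda$, and $S_{\xi''\xi''}=S_{x'\xi''}=0$ at $\rho_0$. Differentiating $p(x',-S_{\xi''},S_{x'},\xi'')=1$ twice in $\xi''$ gives $XH=-p_{\xi''\xi''}$ there. ∎

Call a real distribution $T$ on $\Sigma$ *admissible* for $\Lambda$ if:

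- $T(Xa)=0$ for all smooth $a$, and $T(f)=0$ for all $f\in\mathcal F$;
- $T(a)\ge0$ whenever $a\ge0$ and $a|_{\Lambda^*}=0$;
- in case (R), $T$ is even in $\xi$.

The second condition gives a domination principle:
$$|a|\le b,\quad b|_{\Lambda^*}=0\quad\Longrightarrow\quad |T(a)|\le T(b).\tag{6}$$
Fix a smooth $D\ge0$ on $\Sigma$ that vanishes exactly on $\Lambda^*$ and equals $|I|^2+|z|^2$ near $\Lambda$. In case (R), take $D$ even.

**Proposition 3.** *Let $\Lambda$ be visible.*

*(a) Every admissible distribution is zero.*

*(b) In any normalized chart, the vectors $\partial_J\bar f_i(0)$ span $\mathbb R^d$.*

*Proof of (a).* In case (H) this is immediate. In case (R) it suffices to show that $T\ge0$ near one point of $\Lambda$. Indeed, invariance, minimality and evenness then give $T\ge0$ near $\Lambda^*$, and $T\ge0$ off $\Lambda^*$ by assumption. Since $T(1)=T(p)=0$, it follows that $T=0$.

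We will use the elementary fact that quadratic forms realize every 2-jet at a given point of a sphere.

**Case (V1).** Over a small open set $O\subset M$, the torus is a single sheet. Extend this sheet to a section $\alpha(x)$ of $\Sigma$. Let $a$ be even and supported over $O$, and choose $f\in\mathcal F$ with the same fibrewise 2-jet along $\alpha$. Then
$$|a-f|\le C\chi(x)|\xi\wedge\alpha(x)|^2$$
for a cutoff $\chi\in C_c^\infty(O)$. The right side belongs to $\mathcal F$ and vanishes on $\Lambda^*$. By (6), $T(a)=0$. Thus $T$ vanishes over $O$.

**Case (V2).** Let $\rho_0$ be a simple fold over $x_0$. Use coordinates $(x',y)$ on $M$ and $(x',u)$ on $\Lambda$, with $y=u^2$. Lemma 2 gives $Xu\ne0$, so $Xy=0<X^2y$ at $\rho_0$.

*Step 1: a quadratic form vanishing on the folded sheet.* Split $\xi$ into even and odd parts in $u$. By Whitney's theorem on even functions, $\Lambda$ is locally given by $\xi=\alpha_0(x)+u\alpha_1(x)$, with smooth 1-forms $\alpha_0,\alpha_1$ near $x_0$.

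The nonzero vertical vector $\alpha_1(x_0)$ is tangent to $\Lambda$. It therefore annihilates $d\pi(T_{\rho_0}\Lambda)$ and is a multiple of $dy$. The unit covector $\alpha_0(x_0)$ is orthogonal to $dy$.

Choose a frame $V_1,\dots,V_{d-2}$ of $\ker\alpha_0\cap\ker\alpha_1$. Put $\eta_j=\xi(V_j)$ and $b=|\eta|^2$, with $b=0$ if $d=2$. Let
$$Z=\{\rho\in\Sigma:\pi\rho=x_0,\ Xy(\rho)=0\}.$$
Then $\eta=0$ on $\Lambda^*$ near $\pm\rho_0$, and $b>0$ on $Z\setminus\{\pm\rho_0\}$. Simplicity of the fold says that $Z\cap\Lambda^*=\{\pm\rho_0\}$.

*Step 2: negligible test functions.* Put $w_\delta=\delta^{-1/2}(1+y^2/\delta^2)^{-1}$. Choose a cutoff $\psi\ge0$, equal to 1 near $Z$, such that $\psi b=0$ on $\Lambda^*$. Choose a cutoff $\chi(x)\ge0$, equal to 1 near $x_0$, such that $Xy\ne0$ on the support of $(1-\psi)\chi$.

In a flow box, invariance means that $T(a)$ is a fixed distribution applied to the integral of $a$ along the orbits. Where $Xy\ne0$ we may integrate in $y$, and $\int w_\delta\,dy=O(\delta^{1/2})$. Hence
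$$T\big((1-\psi)\chi bw_\delta\big)=O(\delta^{1/2}).$$
Since $\chi bw_\delta\in\mathcal F$, we also have $T(\psi\chi bw_\delta)=O(\delta^{1/2})$.

Let $\mathcal O$ be a neighbourhood of $Z$ on which $\psi\chi=1$. By (6),
$$\operatorname{supp}a_\delta\subset\mathcal O,\quad |a_\delta|\le C(bw_\delta+\delta^{1/2}D)\quad\Longrightarrow\quad T(a_\delta)\to0.\tag{7}$$

*Step 3: stationary phase.* Near $\rho_0$ the hypersurface $\mathcal G=\{Xy=0\}\subset\Sigma$ is transverse to $X$. The functions $(x,\eta)$ are coordinates on it.

Take a small flow box over $\mathcal G$ inside $\mathcal O$, with points $(g,s)$, where $s$ is the flow time. Write $\mathcal Ia(g)=\int a(g,s)\,ds$. On this box $T=T_0\circ\mathcal I$ for a distribution $T_0$ on $\mathcal G$. We show that $T_0\ge0$ near $\rho_0$.

Let $\psi_0$ be a cutoff in the box, equal to 1 near $\rho_0$, and let $\psi_0^-$ be its reflection in $\xi$. Choose $\psi_1\in C_c^\infty(\mathcal O\cap\{b>0\})$ with $\psi_0+\psi_0^-+\psi_1=1$ near $Z$.

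For a complex quadratic form $q$, stationary phase in $s$ gives, as $\tau\to+\infty$,
$$\mathcal I(\psi_0e^{i\tau y}q)\sim\tau^{-1/2}e^{i\tau y}\sum_{l\ge0}\tau^{-l}L_lq,\qquad L_0q=e^{i\pi/4}(2\pi/X^2y)^{1/2}\,\psi_0q\big|_{\mathcal G}.$$
The operators $L_l$ do not enlarge supports in $x$.

Let $0\le a\in C_c^\infty(\mathcal G)$ be supported sufficiently near $\rho_0$. A quadratic form can have any prescribed 1-jet in $\eta$ along $\{\eta=0\}\subset\mathcal G$. We can therefore choose $q_0,\dots,q_N$ successively, supported over $\pi(\operatorname{supp}a)$, so that
$$f_\tau=\tau^{1/2}e^{i\tau y}\sum_{l\le N}\tau^{-l}q_l$$
satisfies
$$\mathcal I(\psi_0f_\tau)=e^{i\tau y}\Big(a+\sum_{l\le N}\tau^{-l}r_l\Big)+O_{C^N}(\tau^{-1}),\qquad r_l=O(|\eta|^2).$$
Take $N$ at least the order of $T_0$.

Fix $0\le\beta\in C_c^\infty(1,2)$ with integral 1, and set
$$f^\delta=\operatorname{Re}\int\beta(\sigma)f_{\sigma/\delta}\,d\sigma\in\mathcal F,\qquad \Phi(r)=\int\beta(\sigma)\cos(\sigma r)\,d\sigma.$$
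Integration by parts in $\sigma$ gives $|f^\delta|\le Cw_\delta$ and
$$\mathcal I(\psi_0f^\delta)=a\,\Phi(y/\delta)+r^\delta+O_{C^N}(\delta),\qquad |r^\delta|\le C|\eta|^2\delta^{1/2}w_\delta.\tag{8}$$

*Step 4: positivity.* We have $T(f^\delta)=0$. The contribution of $\psi_1f^\delta$ tends to zero by (7). That of $(1-\psi_0-\psi_0^--\psi_1)f^\delta$ tends to zero by nonstationary phase along the orbits. Since $T$ and $f^\delta$ are even, $T(\psi_0f^\delta)\to0$.

Next, $T_0(r^\delta)=T(\tilde r^\delta)$, where
$$\tilde r^\delta(g,s)=r^\delta(g)\,\delta^{-1/2}\beta(s/\delta^{1/2}).$$
On the support of this function, $y(g,s)-y(g,0)=O(\delta)$. Also $\eta(g,s)-\eta(g,0)=O(\delta^{1/2}D^{1/2})$, because $X\eta$ vanishes on $\Lambda$. Hence $|\tilde r^\delta|\le C(b+\delta D)w_\delta$, and (7) gives $T_0(r^\delta)\to0$.

It follows from (8) that $T_0(a\Phi(y/\delta))\to0$. The function $a(1-\Phi(y/\delta))$ is nonnegative and vanishes on $\Lambda\cap\mathcal G\subset\{y=0\}$. Therefore
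$$T_0(a)=\lim_{\delta\to0}T_0\big(a(1-\Phi(y/\delta))\big)\ge0.$$
This proves (a).

*Proof of (b).* Suppose that $c\in\mathbb R^d$ and that $\mathcal L(a)=c\cdot\partial_J\bar a(0)$ vanishes on all $f_i$, hence on $\mathcal F$. Taking $a=p$ gives $c\cdot(\omega,\Omega)=0$. By (1), $\mathcal L$ then annihilates multiples of $p-1$. So $\mathcal L(a)$ depends only on the 2-jet of $a|_\Sigma$ along $\Lambda$.

In case (H), choose $f\in\mathcal F$ equal to $c\cdot J$ on $\Sigma$ near $\Lambda$. Then $0=\mathcal L(f)=|c|^2$.

In case (V1), choose $f$ with the 2-jet of $\chi(x)\,c\cdot J$ along $\Lambda$, where $\chi\ge0$ is a bump function at the single sheet. Then $0=\mathcal L(f)=|c|^2\mu_\Lambda(\chi)$, so $c=0$.

In case (V2), $\mathcal L$ is invariant because the chart is normalized. It involves only first derivatives, so it vanishes on nonnegative functions that vanish on $\Lambda$. Its even part is thus admissible, and is zero by (a). Since $\Lambda\cap(-\Lambda)=\emptyset$, again $c=0$. ∎

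## 5. Proof of Theorem B

Fix $t$ for which (3) holds for all $i$.

Let $w$ be a unit vector in the spectral subspace of $P$ for $[E-1,E+1]$, where $E\asymp h^{-2}$. The commutator formula and the sharp Gårding inequality give, for some fixed $s$,
$$|W_w(Xa)|\le Ch\|a\|_{C^s},\qquad W_w(a)\ge-Ch\|a\|_{C^s}\quad\text{if }a\ge0.\tag{9}$$
The symbol calculus also gives $W_w(f_i)=E^{-1}\langle Q_iw,w\rangle+O(h)$.

**Lemma 4.** *Suppose that charts of stable tori $\Lambda_n$, with common constants in (2), converge to a chart of a visible torus $\Lambda$. Let $h_n\to0$, and let the unit vectors $w_n$ satisfy (9). Suppose that, for some $\varepsilon\in(0,1)$ and each $i$,*
$$W_{w_n}(f_i)-\mu_{\Lambda_n}(f_i)=O(h_n^\varepsilon).$$
*Then $W_{w_n}(D_n)=O(h_n^\varepsilon)$, where $D_n\to D$ are the functions of §4.*

*Proof.* Write $W_n=W_{w_n}$ and $\mu_n=\mu_{\Lambda_n}$. Let $I_n$ be the coordinate $I$, cut off near $\Lambda_n$. In case (R), replace $W_n$ by its even part, extend $I_n$ evenly, and use only even test functions.

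Every test function can be written as
$$a=\mu_n(a)+c\cdot I_n+Xa_1+a_2,\qquad a_2=O(D_n).\tag{10}$$
To obtain this, use (1) and (2) to remove coboundaries in three steps. First remove the nonconstant part of $a|_{\Lambda_n}$, then the terms linear in $z,\bar z$, and then the nonconstant part of the coefficient of $I$. The vector $c$ and each seminorm of $a_1,a_2$ are bounded by a seminorm of $a$, uniformly in $n$.

Put $m_n=|W_n(D_n)|+|W_n(I_n)|$. Suppose that $m_n/h_n^\varepsilon\to\infty$ along a subsequence. By (9) and (10), the distributions
$$T_n=(W_n-\mu_n)/m_n$$
are bounded in the dual of some $C^{s'}$. Let $T$ be a weak limit. Then $|T(D)|+|T(I)|=1$.

The distribution $T$ is invariant by (9). It annihilates each $f_i$ by hypothesis, and hence annihilates $\mathcal F$.

Now let $a\ge0$ vanish on $\Lambda^*$. Composing $a$ with diffeomorphisms that tend to the identity gives $a_n\ge0$ vanishing on $\Lambda_n^*$, with $a_n\to a$ in $C^\infty$. By (9), $T(a)=\lim T_n(a_n)\ge0$.

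Thus $T$ is admissible and nonzero, contradicting Proposition 3(a). ∎

Let $\Pi$ be the spectral projector of $h^2P$ on the interval of radius $h^{2d+3}$ about $K_\nu$. Then $\Pi v_\nu=v_\nu+O(h^\infty)$. In case (R) the same holds for $\bar v_\nu$. Moreover $\langle v_\nu,\bar v_\nu\rangle=O(h^\infty)$, since $\Lambda\cap(-\Lambda)=\emptyset$. So $\Pi$ has at least the asserted rank.

Suppose that the rank is larger along some sequence of charts, indices $\nu$ and values $h\to0$. Pass to a subsequence along which the normalized charts converge.

**Step 1: the other quasimodes are separated.** We claim that, far enough along the sequence,
$$|K_\lambda-K_\nu|>2h^{2d+3}\qquad\text{whenever }\lambda\ne\nu,\ |J_\lambda|\le h^{\varepsilon/4}.\tag{11}$$
If this fails, apply (3) to the interval of radius $3h^{2d+3}$ about $K_\nu$. The right side of (3) is then $o(h)$. With $F_i$ the function of Proposition 1(ii) for $Q_i$, we get
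$$F_i(J_\lambda;h)-F_i(J_\nu;h)=o(h)\qquad\text{for each }i.$$
By Proposition 3(b), some $d$ of the $F_i$ form a uniformly bi-Lipschitz map near $J=0$. This contradicts $|J_\lambda-J_\nu|\ge h$, and proves (11).

**Step 2: there is no extra eigenfunction.** Choose a unit $w\in\operatorname{Ran}\Pi$ orthogonal to $v_\nu$, and also to $\bar v_\nu$ in case (R). By (11), $\Pi v_\lambda=O(h^\infty)$ for the other $\lambda$ with $|J_\lambda|\le h^{\varepsilon/4}$. There are only polynomially many of these, so
$$\sum_{|J_\lambda|\le h^{\varepsilon/4}}|\langle w,v_\lambda\rangle|^2=O(h^\infty).\tag{12}$$

By (3) and Proposition 1(ii), $W_w(f_i)=\mu_\Lambda(f_i)+O(h^\varepsilon)$ for each $i$. Lemma 4 gives
$$W_w(D)=O(h^\varepsilon).\tag{13}$$

Extend $D$ homogeneously with degree 0. The symbol in Proposition 1(iii) satisfies $\chi|J|^2\le C(D+(p-1)^2)$. Also $\|(h^2P-1)w\|=O(h^\varepsilon)$. The sharp Gårding inequality therefore gives
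$$\sum_\lambda|J_\lambda|^2|\langle w,v_\lambda\rangle|^2=\langle U|\hat J|^2U^*w,w\rangle=O(h^\varepsilon).$$
Together with (12), this yields $\|U^*w\|^2=O(h^{\varepsilon/2})$. In case (R), the same argument applies to $\bar w$.

By Proposition 1(iii), the mass of $w$ in a fixed neighbourhood of $\Lambda^*$ tends to zero. This contradicts (13).

**Step 3: conclusion.** The rank is therefore as asserted for all small $h$. So $\operatorname{Ran}\Pi$ is spanned, modulo $O(h^\infty)$, by $v_\nu$ in case (H) and by $v_\nu,\bar v_\nu$ in case (R). This gives the eigenvalue estimate.

In case (R), any real orthonormal basis of $\operatorname{Ran}\Pi$ differs from $(\sqrt2\operatorname{Re}v_\nu,\sqrt2\operatorname{Im}v_\nu)$ by an element of $O(2)$, modulo $O(h^\infty)$. Thus (4) holds in $L^2$ in both cases. All the Sobolev norms involved are polynomially bounded, so interpolation gives (4) in $C^\infty$. ∎

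## 6. Proof of Theorem C

We show that a singular torus without simple folds satisfies too many equations. The argument does not require the tori to persist under perturbation.

### 6.1. Defects

A *defect* of a KAM torus $\Lambda$ is a pair $(\rho,\rho')$ of its points, of one of the following three types. In the coordinates of Lemma 2 at $\rho$, each type imposes two equations on $\rho'$.

1. **Higher corank.** Here $\rho'=\rho$ has corank $r\ge2$. The equations are $H_{11}=H_{12}=0$.
2. **Degenerate corank one.** Here $\rho'=\rho$ has corank 1 and is not a fold. The equations are $H=\partial_{\xi''}H=0$.
3. **Tangency.** Here $\rho$ is a fold with local caustic $x''=Y(x')$. The point $\rho'\ne\rho$ lies over $\pi\rho$ and has velocity $v$ tangent to the caustic. The equations are $x''=Y(x')$ and $v''=dY(x')v'$ at $\rho'$.

We regard $r$ as part of the type. Nearby defects of the same type, on nearby tori, satisfy the corresponding equations in the same coordinates.

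Put $L=d+1$. A *marking* consists of $L$ disjoint defects $(\rho_a,\rho_a')$ of one type, subject to the following condition. Each $\rho_a$ is interior to a compact orbit segment that contains no other marked point, and whose endpoints project to regular values of $\pi|_\Lambda$.

Fix a countable atlas of cotangent coordinates on $T^*M$. A *coordinate projection* is a map to $\mathbb R^{d-1}$ that selects $d-1$ coordinates in one of these charts.

**Lemma 5.** *Suppose that $\pi|_\Lambda$ has critical points but no simple fold. Then, for some type and some coordinate projection $\sigma$, the points $(\sigma\rho_1',\dots,\sigma\rho_L')$ arising from markings contain a nonempty open subset of $\mathbb R^{(d-1)L}$.*

*Proof.* Take a critical point of minimal corank $r$. By Lemma 2, $\Gamma=\{\operatorname{tr}H=0\}$ is locally a hypersurface of $\Lambda$ transverse to $X$.

Along each nearby orbit, $H$ passes from positive definite to negative definite, so it is singular at some time. By minimality of $r$, it vanishes at that time. Thus $\Gamma$ is the local critical set, and all its points have corank $r$. This is as in Warner's study of the conjugate locus [W].

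If $r\ge2$, all points of $\Gamma$ are defects of type 1. If $r=1$ and $\Gamma$ contains no fold, they are all of type 2. Otherwise, shrink $\Gamma$ so that it consists of folds. None of these is simple, so each is the first point of a defect of type 3.

In the first two cases choose $\sigma$ to give local coordinates on $\Gamma$. In the third, choose base coordinates that parametrize the caustic.

By Lemma 2 the critical set is nowhere dense in $\Lambda$. With Sard's theorem, this shows that the points over regular values form an open dense subset of $\Lambda$. Hence an open dense set of points of $\Gamma$ have short orbit segments with the required endpoints.

Any $L$ distinct such points give a marking. For type 3, note that a short segment through a fold meets the preimage of the local caustic only at that fold. ∎

### 6.2. Nearby tori

Fix $N$ and a type. Let $\mathcal B$ be the set of triples consisting of $t$, a KAM torus of $p_t$ with $C_0=N$ in (2), and a marking. The torus is given with a parametrization that linearizes the flow. With the product and $C^\infty$ topologies, $\mathcal B$ is an analytic subset of a Polish space.

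Fix a base point of $\mathcal B$, with torus $\Lambda$, and a chart for $\Lambda$. Nearby tori are graphs
$$I=\zeta(\theta)=c+d\phi(\theta),\qquad c\in\mathbb R^d.$$
For $f\in\mathcal F$, let $\phi_f$ be the mean-zero solution on $\Lambda$ of
$$X\phi_f=\mu_\Lambda(f)-f.$$

**Lemma 6.** *Fix $m$. Take two sequences in $\mathcal B$ that tend to the base point and whose parameters agree, term by term, beyond the first $m$ coordinates. Let $\Delta$ denote their difference. For each $s$, eventually*
$$\|\Delta\zeta\|_{C^s}\le C_s(|\Delta t|+|\Delta c|).\tag{14}$$
*If $(\Delta t,\Delta c)/\epsilon_n\to(\dot t,\dot c)$, then $\Delta\zeta/\epsilon_n\to\dot c+d\phi_f$ in $C^\infty$, where $f=\sum\dot t_if_i$.*

*Proof.* Subtracting the two equations $p_t(\theta,\zeta)=1$ gives
$$V\cdot\Delta\zeta+\sum\Delta t_i\,f_i(\theta,\zeta)=O((\Delta\zeta)^2).\tag{15}$$
Here $V$ is the Hamiltonian field on one of the tori, projected to $\mathbb T^d$. It is conjugate to a uniformly Diophantine constant field, by diffeomorphisms that tend to the identity. Hence, for a fixed $s_0$,
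$$\|\Delta\zeta\|_{C^s}\le C_s\big(|\Delta t|+|\Delta c|+\|\Delta\zeta\|^2_{C^{s+s_0}}\big).$$
By interpolation,
$$\|\Delta\zeta\|^2_{C^{s+s_0}}\le C\|\Delta\zeta\|_{C^s}\|\Delta\zeta\|_{C^{s+2s_0}}=o(\|\Delta\zeta\|_{C^s}).$$
This proves (14). The difference quotients are therefore precompact in $C^\infty$, and (15) identifies their limit. ∎

### 6.3. The defect equations are independent

Let $\theta_a$ be the angle coordinate of $\rho_a'$. The $2L$ defect equations depend smoothly on $p_t$, $\zeta$ and the $\theta_a$. Linearize them at the base point, with $\dot p=f$ and $\dot\zeta=\dot c+d\phi_f$. The result has the form
$$\mathcal Af+\mathcal A'(\dot c,\dot\theta_1,\dots,\dot\theta_L)=0,\tag{16}$$
where $\mathcal A:\mathcal F\to\mathbb R^{2L}$ is continuous and linear.

**Lemma 7.** *The map $\mathcal A$ is onto.*

*Proof.* If $f$ vanishes near all the points $\pi\rho_a$, then $\mathcal Af$ depends only on finite jets of $d\phi_f$ at the marked points.

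*Step 1: local first integrals suffice.* Fix $a$. Let $\phi$ be a germ on $\Lambda$ at $\rho_a$ with $X\phi=0$, and take the zero germ at the other marked points. The deformation $d\phi$ changes the generating function of Lemma 2 by $\dot S=\phi$, up to a constant. We check that such germs change the two equations of the $a$-th defect arbitrarily.

Since $X$ is not vertical, the differentials of first integrals separate the vectors of $\ker d\pi$. For type 1, a first integral vanishing to second order can therefore have any Hessian on $\ker d\pi$. For type 2, use $\phi=c_2g^2+c_3g^3$, where $Xg=0$, $g(\rho_a)=0$ and $\partial_{\xi''}g\ne0$.

For type 3, the caustic changes by $\dot Y=-\partial_{\xi''}\phi|_\Gamma$, where $\Gamma$ is the fold locus. Along $\Gamma$, write $\partial_{\xi''}$ as a multiple of $X$ plus a field $V$ tangent to $\Gamma$. Then $V\ne0$ and $\dot Y=-V\phi$. Since $\phi|_\Gamma$ is arbitrary, so is the 1-jet of $\dot Y$. This suffices, because $v'\ne0$.

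*Step 2: these jets can be approximated.* Let $w_\pm$ be the endpoints of the segment through $\rho_a$. On a thin flow tube in $\Lambda$ around the segment, choose a real first integral $g$ with $g(\rho_a)=0$. Near $w_\pm$ the projection is a diffeomorphism, so $g=g_\pm\circ\pi$ there.

Only finitely many other points of $\Lambda$ lie over $\pi w_\pm$. Their velocities are not parallel to that of $w_\pm$, since $\Lambda\cap(-\Lambda)=\emptyset$. For a generic choice of $dg(\rho_a)$, we thus have $X(g_\pm\circ\pi)\ne0$ at all of them.

On the tube set $\Phi_\tau=e^{i\tau g}b_\tau\chi$. Here $\chi$ is a cutoff in the flow time, equal to 1 near $\rho_a$, whose derivative is supported near the times of $w_\pm$. The first integral $b_\tau$ is a fixed small transversal cutoff times a Taylor polynomial of $e^{-i\tau g}\phi$. Thus $\Phi_\tau$ has the required jet at $\rho_a$, and the seminorms of $b_\tau$ are bounded by a fixed power of $\tau$.

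The function $X\Phi_\tau$ is supported near $w_\pm$. Transfer it by $\pi$ to a function $F_\tau$ on $M$. On the other sheets over $\operatorname{supp}F_\tau$, the phase is nonstationary along $X$. Repeated division by $i\tau X(g_\pm\circ\pi)$ gives
$$F_\tau\circ\pi=X(\Phi_\tau+\Psi_\tau)+O_{C^\infty}(\tau^{-\infty})\quad\text{on }\Lambda,$$
with $\Psi_\tau$ supported over small neighbourhoods of $\pi w_\pm$. These neighbourhoods contain no critical values, so $\Psi_\tau$ vanishes near every marked point.

Now $f=-(\operatorname{Re}F_\tau)\,p$ belongs to $\mathcal F$ and vanishes near the projections of the marked points. By (2),
$$d\phi_f=\operatorname{Re}d(\Phi_\tau+\Psi_\tau)+O_{C^\infty}(\tau^{-\infty}).$$
With Step 1, this shows that the range of $\mathcal A$ is dense in $\mathbb R^{2L}$. Hence $\mathcal A$ is onto. ∎

### 6.4. Counting dimensions

By density, $\mathcal A$ is already onto on the span of some $f_1,\dots,f_m$. The solutions $(\dot t_1,\dots,\dot t_m,\dot c,\dot\theta)$ of (16) then form a space $\mathcal N$ of dimension
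$$m+d+(d-2)L<m+(d-1)L,$$
where the inequality holds because $L=d+1$.

For two sequences as in Lemma 6, every limit of the normalized differences of $(t_1,\dots,t_m,c,\theta)$ lies in $\mathcal N$. Consequently the base point has a neighbourhood $\mathcal U\subset\mathcal B$ with the following property. For each fixed tail $(t_{m+1},t_{m+2},\dots)$, orthogonal projection to $\mathcal N$ is bi-Lipschitz on the vectors $(t_1,\dots,t_m,c,\theta)$ that occur in $\mathcal U$.

By (14), after shrinking $\mathcal U$, the points $\rho_a'$ are Lipschitz functions of these vectors.

Fix a coordinate projection $\sigma$, and consider the set of points
$$(t,\sigma\rho_1',\dots,\sigma\rho_L')\in[-1,1]^{\mathbb N}\times\mathbb R^{(d-1)L}$$
arising from $\mathcal U$. This set is analytic, hence measurable. Each of its slices with fixed tail has Hausdorff dimension at most $\dim\mathcal N$, so is null in $\mathbb R^{m+(d-1)L}$. By Fubini's theorem, the whole set is null.

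Countably many such neighbourhoods cover $\mathcal B$. There are also only countably many choices of $N$, of the type and of $\sigma$. By Fubini's theorem again, for almost every $t$ the points $(\sigma\rho_a')_{a\le L}$ arising from all markings form a null set. Lemma 5 now proves the first assertion of Theorem C.

If $\pi|_\Lambda$ has no critical point, it is a finite covering of $M$ by a torus. Suppose that $M=\mathbb T^d$. The covering is then normal, and its deck transformations $\gamma$ act trivially on $H^1(\Lambda;\mathbb R)$. Let $\alpha$ be the closed form $\xi\,dx|_\Lambda$. The form $\gamma^*\alpha-\alpha$ is exact, so it vanishes at some point $\rho$. This means that $\gamma\rho=\rho$, so $\gamma$ is the identity. Thus $\Lambda$ is a graph and satisfies (V1). ∎

## 7. Proof of Theorem D

Fix $t$ for which Theorem B holds and all KAM tori are visible.

**A compact family.** Let $\mathcal C$ be a compact family of KAM tori, and let $\mathcal K_{\mathcal C}$ be the union of the corresponding sets $\Lambda^*$. Let $\mathcal R_{\mathcal C}$ be the set of indices of the eigenfunctions that Theorem B provides for $\mathcal C$, with $\varepsilon=1/4$ and all small $h$.

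By (4) and Proposition 1(ii), assertion (a) holds on $\mathcal R_{\mathcal C}$. In case (R) the cross terms between $v_\nu$ and $\bar v_\nu$ are negligible, since their microsupports are disjoint.

We claim that $\mathcal R_{\mathcal C}$ has lower density at least $\mu_L(\mathcal K_{\mathcal C})$. Let $\Pi_h$ project onto the span of the $u_j$ with $j\in\mathcal R_{\mathcal C}$ and $h^2E_j\le1$.

Partition $M$, up to a null set, into finitely many open coordinate patches. Fix a real $\phi\in C_c^\infty(\mathbb R^d)$ of $L^2$ norm 1. In each patch use the coherent states
$$\phi_{x,\xi}(y)=h^{-d/4}\phi\big((y-x)/\sqrt h\big)e^{iy\cdot\xi/h},$$
restricted to that patch. Their resolution of the identity gives
$$\operatorname{Tr}\Pi_h=(2\pi h)^{-d}\sum_{\text{patches}}\int\|\Pi_h\phi_{x,\xi}\|^2\,dx\,d\xi.\tag{17}$$

Let $x$ lie in the patch, and suppose that $(x,\xi/s)$ lies on a torus of $\mathcal C$, where $0<s<1$. Apply Proposition 1 with semiclassical parameter $h'=h/s$. Part (iii) gives
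$$\|U^*\phi_{x,\xi}\|\to1,\qquad \big\||\hat J|U^*\phi_{x,\xi}\big\|^2=O(h).$$
So $\phi_{x,\xi}$ is within $o(1)$ of the span of the $v_\nu$ with $|J_\nu|\le(h')^{1/4}$. By Theorem B these quasimodes lie in $\operatorname{Ran}\Pi_h$ modulo $O(h^\infty)$, since their energies are $(s^2+o(1))h^{-2}$. Hence $\|\Pi_h\phi_{x,\xi}\|\to1$. In case (R), complex conjugation gives the same conclusion over $-\Lambda$.

Fatou's lemma in (17), together with Weyl's law, proves the claim.

The local Weyl law states that $n^{-1}\sum_{j\le n}W_{u_j}\to\mu_L$. Therefore every subsequential limit of
$$\frac1n\sum_{j\le n,\ j\in\mathcal R_{\mathcal C}}W_{u_j}$$
is a positive measure bounded above by $\mu_L$. It is supported in the compact set $\mathcal K_{\mathcal C}$ by (a), and its mass is at least $\mu_L(\mathcal K_{\mathcal C})$ by the claim. So it equals $\mu_L|_{\mathcal K_{\mathcal C}}$.

**Exhaustion.** The charts on $\mathbb T^d\times\{|I|\le1/N\}$ with $C_0=N$ form a Polish space. The union of their tori is the image of the continuous map $(\kappa,\theta)\mapsto\kappa(\theta,0)$, and these unions increase to $\mathcal K$.

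By Choquet's capacitability theorem [Ke, §30], a continuous image of a Polish space is measurable, and its measure is the supremum of the measures of the images of compact sets. So there are compact families $\mathcal C_l$ with $\mu_L(\mathcal K\setminus\mathcal K_{\mathcal C_l})\to0$.

Choose $n_l$ with $n_l/n_{l-1}\to\infty$, so large that beyond $n_l$ the following hold for $\mathcal C_l$:

- the error in (4) is at most $j^{-l}$ in $C^l$;
- the two weak convergences just proved hold within $1/l$ on the first $l$ members of a fixed dense sequence of test functions.

Let $\mathcal R$ agree with $\mathcal R_{\mathcal C_l}$ on $[n_l,n_{l+1})$. This gives (a) and the first limit in (b). The second limit follows from the local Weyl law. Testing against the constant 1 gives the density of $\mathcal R$.

**The irregular part.** We use the standard argument for quantum ergodicity [Z, Ch. 15]. Let $a$ be real and smooth. Let $a_*$ be its mean on $\Sigma\setminus\mathcal K$, and let $a_T$ be its average along the flow over $[0,T]$. By (9) and Cauchy–Schwarz,
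$$|W_{u_j}(a)-a_*|^2\le W_{u_j}\big((a_T-a_*)^2\big)+o(1).$$
By (b),
$$\limsup_{n\to\infty}\frac1n\sum_{j\le n,\ j\notin\mathcal R}|W_{u_j}(a)-a_*|^2\le\int_{\Sigma\setminus\mathcal K}(a_T-a_*)^2\,d\mu_L.$$
Under the hypothesis of (c), the right side tends to zero as $T\to\infty$, by the mean ergodic theorem. A diagonal extraction over a countable dense set of $a$ proves (c). ∎
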